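\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{intheorem}{Theorem}
\theoremstyle{definition}
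\newtheorem{definition}[theorem]{Definition}
\newtheorem{myalgorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\title[Frobenius matrices and $p$-adic heights]{Frobenius matrices and $p$-adic heights\\ in polylogarithmic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a curve of fixed genus with good reduction at an odd prime $p$. The algorithms in use for the matrix of Frobenius on the de Rham cohomology of $X$, and hence for canonical $p$-adic heights, take at least about $p^{1/2}$ steps. We give a Las Vegas algorithm that computes this matrix modulo $p^n$ in expected time polynomial in $n\log p$. It applies to all principally polarized abelian varieties of fixed dimension, ordinary or not. Using the Poincar\'e torsor, we obtain the same bound for canonical $p$-adic heights and regulators. As a by-product, for $p\equiv 3 \bmod 4$ the class number of $\Q(\sqrt{-p})$ can be computed modulo $4$ in expected polynomial time.
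\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g\geq 1$ over $\Q$, and let $p>2$ be a prime of good reduction. The Frobenius endomorphism of the special fiber acts on $\HdR(X/\Q_p)$, and most explicit $p$-adic computations with $X$ begin with the matrix of this action. Kedlaya \cite{Ked} showed how to compute it for hyperelliptic curves. It is the input to the standard algorithms for Coleman integrals \cite{BBK}, for canonical $p$-adic heights \cite{MST,Har08,BB}, and for cohomological quadratic Chabauty \cite{BDMTV}. Duque-Rosero, Hashimoto, and Spelier \cite{DHS} showed that the geometric quadratic Chabauty method of Edixhoven and Lido \cite{EL} can also be expressed through $p$-adic heights.

The cost of computing this matrix is exponential in the length $\log p$ of the prime. Kedlaya's algorithm and its extension to general curves \cite{Tui} take time $p^{1+o(1)}$. For hyperelliptic curves Harvey \cite{Har07}, building on \cite{BGS}, lowered this to $p^{1/2+o(1)}$. He later obtained polynomial time on average when all primes up to a bound are treated together \cite{Har14}. For a single prime, the algorithms of Schoof \cite{Sch} and Pila \cite{Pil} run in time polynomial in $\log p$, but they return only the characteristic polynomial. This does not say how Frobenius acts on a given differential form. For an ordinary elliptic curve, for example, it does not give the unit root eigenline, on which the canonical height depends.

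We show that the whole matrix can be computed in time polynomial in $\log p$. Recall that a \defi{Las Vegas algorithm} may use random bits, but always returns the correct answer.

\begin{intheorem}[Theorem~\ref{thm:main}]\label{in:A}
Let $Y$ be an affine scheme of finite type over $\Z$. Let $\calX\to Y$ be a smooth proper family of geometrically connected curves, or a principally polarized abelian scheme, with a chosen basis of $\HdR(\calX/Y)$. There is a Las Vegas algorithm that takes a finite field $\F_q$ of odd characteristic, an integer $n\geq1$, and a point $s\in Y(W_n(\F_q))$, and returns the matrices of Frobenius and Verschiebung on $\HdR(\calX_s/W_n(\F_q))$. Its expected running time is $(n\log q)^{O(1)}$.
\end{intheorem}

The algorithm and the implied constant depend only on the family. One can take a single curve over $\Q$, all hyperelliptic curves of genus $g$, or all tricanonically embedded curves of genus $g$. The output determines the filtered $\varphi$-module of the fiber to any precision. In particular it gives the Cartier--Manin matrix, the Ekedahl--Oort type, and, for an ordinary elliptic curve, the value of Katz's $p$-adic Eisenstein series $E_2$. Our main application is the following.

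\begin{intheorem}[Theorem~\ref{thm:local} and Corollary~\ref{cor:global}]\label{in:B}
Let $J$ be a principally polarized abelian variety over $\Q$ and let $P,Q\in J(\Q)$. There is a Las Vegas algorithm that takes an odd prime $p$ of good ordinary reduction and an integer $n\geq 1$, and returns the canonical cyclotomic $p$-adic height $h(P,Q)$ modulo $p^n$ in expected time $(n\log p)^{O(1)}$. The same bound holds for the $p$-adic regulator of $J$, and for the local height at $p$ of any $\Z_p$-point of the Poincar\'e torsor.
\end{intheorem}

Theorem~\ref{in:A} has elementary consequences even modulo $p$.

\begin{intheorem}[Theorem~\ref{thm:binomial}]\label{in:C}
Fix rational numbers $0<\beta<\alpha<1$. The binomial coefficient $\binom{\lfloor \alpha p\rfloor}{\lfloor \beta p\rfloor}$ can be computed modulo $p$ in expected time $(\log p)^{O(1)}$. For $p\equiv 3\bmod 4$, so can the sign in $\left(\frac{p-1}{2}\right)!\equiv\pm1 \bmod p$ and the class number of $\Q(\sqrt{-p})$ modulo $4$.
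\end{intheorem}

The closest earlier work is that of Robert. Following the attacks on the SIDH cryptosystem \cite{CD,MMPPW}, he combined a lemma of Kani \cite{Kan} with Zarhin's trick to embed any isogeny in a higher-dimensional isogeny whose degree has only small prime factors \cite{Rob23,Rob22a}. In \cite{Rob22b} he lifts such an embedding of Verschiebung step by step. This computes the canonical lift of an ordinary elliptic curve, and the action of Verschiebung on its tangent space, in time polynomial in $\log p$. He also outlines the case of ordinary abelian varieties. Earlier, Couveignes and Henocq \cite{CH} had computed canonical lifts by lifting a cycle of small isogenies. The embedding and the idea of lifting it, which we use in Section~\ref{sec:lift}, are due to these authors.

The canonical lift exists only in the ordinary case, and it corresponds to the slope one subspace of cohomology, whereas heights require the slope zero subspace. We do not look for a canonical lift. We run the chain of isogenies once, on a first-order deformation of a power of the given lift, and recover the action on all of $\HdR$ from the Kodaira--Spencer isomorphism. We know of no earlier proof of Theorem~\ref{in:A} or Theorem~\ref{in:B}, even for elliptic curves, nor of Theorem~\ref{in:C}.

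These are results about complexity. The exponent that our proof gives is very large and grows with $g$, and we make no claim of practicality. We do not treat general iterated Coleman integrals, and quadratic Chabauty must still visit about $p$ residue disks.

\section{Overview and Set-up}\label{sec:setup}

Let $k=\F_q$ be a finite field of characteristic $p>2$, given as $\F_p[t]/(f)$. Let $R\coloneqq W_n(k)$, given by a lift of $f$ to $\Z/p^n\Z$, and let $\sigma$ be the Frobenius automorphism of $R$, which is computed by Hensel's lemma. Set
\[
S\coloneqq R[\eps]/(\eps^2).
\]
This is a local ring whose maximal ideal $\mm=(p,\eps)$ satisfies $\mm^{n+1}=0$. A bar denotes reduction to the residue field.

A family of curves and its relative Jacobian have the same first de Rham and crystalline cohomology. We therefore fix a principally polarized abelian scheme $\calJ\to Y$ of dimension $g\geq 1$, with a basis of $\HdR(\calJ/Y)$. Given $s\in Y(R)$, put $J\coloneqq\calJ_s$ and $J'\coloneqq\calJ_{\sigma(s)}$. Let
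\[
\pi\colon \ol J\to \ol J{}',\qquad \pi^\dagger\colon\ol J{}'\to\ol J
\]
be the relative Frobenius and the Verschiebung. They are adjoint for the principal polarizations, and both composites equal $p$. Since $\HdR(J/R)$ is the crystalline cohomology of $\ol J$ over $R$, they induce linear maps between $\HdR(J/R)$ and $\HdR(J'/R)=\sigma^*\HdR(J/R)$. Our goal is to find the matrices of these two maps.

The isogeny $\pi$ has large degree, is inseparable, and in general does not lift to $J$. We place it as one entry of a matrix $\kappa$ acting on $\ol J{}^4\times\ol J{}'^4$, chosen so that $\kappa$ is a composite of \'etale isogenies of small degree. An \'etale isogeny lifts to every deformation of its source. The target of the lift is another deformation of the same variety, and the Gauss--Manin connection compares the cohomology of the two. It is easy to follow invariant differentials through the lift, but they span only half of $\HdR$. The variable $\eps$ supplies the other half.

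\subsection{Computing with fixed schemes}

We call an object \defi{fixed} if it does not depend on the input $(k,n,s)$. Implied constants may depend on all fixed objects. Unless stated otherwise, \defi{polynomial} means $(n\log q)^{O(1)}$.

We compute in the rings $k$, $R$, and $S$, in their unramified extensions of polynomial degree, and in dual numbers over $S$. Each such ring $B$ is local and is free of polynomial rank over $\F_p$ or $\Z/p^n\Z$. So arithmetic in $B$, testing for units, and solving linear systems of polynomial size all take polynomial time. If a submodule of $B^r$ is a direct summand, then Gaussian elimination with unit pivots turns any generating set into a basis. It also gives a basis of the quotient and coordinates on the Grassmannian.

For each fixed scheme $Y_1$ of finite type over $\Z$ we choose finitely many affine charts with presentations. Since $B$ is local, a point of $Y_1(B)$ lies in one chart, and we record it by its coordinates there.

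\begin{lemma}\label{lem:fixed}
Let $\phi\colon Y_1\to Y_2$ be a fixed morphism of schemes of finite type over $\Z$.
\begin{enumerate}
\item The map $Y_1(B)\to Y_2(B)$ can be evaluated with $O(1)$ operations in $B$. If $\phi$ is an immersion, the same holds for its inverse on the image.
\item Suppose that $\phi$ is smooth. Given $y_2\in Y_2(B)$ and a point $\ol y_1$ over $\ol y_2$ with values in the residue field, a lift $y_1\in Y_1(B)$ of $\ol y_1$ over $y_2$ can be found in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover the charts of $Y_1$ by finitely many principal open sets, each mapping into a chart of $Y_2$. On each of them $\phi$ is given by fixed rational functions, and unit tests find one that contains the given point. If $\phi$ is an immersion, then $Y_1$ is covered by closed subschemes of principal open sets in the charts of $Y_2$, and we argue in the same way.

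For (2), lift through the successive powers of the maximal ideal. Each of the $O(n)$ steps is a linear system, and smoothness says that it has a solution.
\end{proof}

The finitely many formulas used in Lemma~\ref{lem:fixed} are part of the algorithm. The lemma covers the group law of a fixed group scheme and any fixed map of vector bundles, and we use it for these without further mention.

\subsection{Structure of the paper}

Section~\ref{sec:moduli} describes how we represent abelian schemes, and shows how to recover the action of an endomorphism on cohomology from one lift of it over $S$. Section~\ref{sec:isog} computes isogenies of small degree over $S$ by linear algebra. Section~\ref{sec:lift} constructs and lifts $\kappa$, and Section~\ref{sec:main} assembles the main algorithm. We treat $p$-adic heights in Section~\ref{sec:heights} and binomial coefficients in Section~\ref{sec:binomial}. Section~\ref{sec:example} illustrates the mechanism on an elliptic curve over $\F_7$.

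\section{The moduli space and its de Rham cohomology}\label{sec:moduli}

\subsection{The scheme \texorpdfstring{$H$}{H}}

Put $d\coloneqq 8g$ and $m\coloneqq 6^d-1$. For a principally polarized abelian scheme $(A,\lambda)$ of dimension $d$ with Poincar\'e bundle $\calP$, define
\[
\calL_A\coloneqq(\id,\lambda)^*\calP^{\otimes 3}.
\]
This line bundle is symmetric and very ample, it induces the polarization $6\lambda$, and its direct image has rank $m+1$. An \defi{$N$-isogeny} is an isogeny $f\colon A\to A'$ with $f^\vee\lambda' f=N\lambda$. By the functoriality of the Poincar\'e bundle, it satisfies
\begin{equation}\label{eq:pull}
f^*\calL_{A'}\simeq \calL_A^{N}.
\end{equation}

Let $H$ be the moduli scheme of pairs $(A,\lambda)$ together with an identification of the projective space of $\calL_A$ with $\PP^m$. By \cite[Proposition~7.3]{GIT}, it is a locally closed subscheme of the Hilbert scheme of pointed subschemes of $\PP^m_\Z$. Let $\calA\subset\PP^m_H$ be the universal abelian scheme, and write $A_x$ for its fiber at $x\in H(B)$. The group $\GL_{m+1}$ acts on $H$ by changes of coordinates.

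Fix an integer $\delta\geq2$ that bounds the Castelnuovo--Mumford regularity of the ideal sheaves of all fibers. Let $I_j\subset B[X_0,\dots,X_m]_j$ be the module of forms of degree $j$ that vanish on $A_x$. For $j\geq\delta$ it is a direct summand generated by the multiples of $I_\delta$, with quotient
\[
\Gamma_j\coloneqq H^0(A_x,\calL_{A_x}^j).
\]
Sending $x$ to $I_\delta$ and the origin of $A_x$ is an immersion of $H$ in the product of a Grassmannian and $\PP^m$. By Lemma~\ref{lem:fixed}, we can therefore pass freely between $x$ and these data. We can then compute the modules $\Gamma_j$ for $j\geq\delta$, and the products between them, with $j^{O(1)}$ operations in $B$.

\subsection{Period matrices}

Let $\nabla$ be the Gauss--Manin connection on $\HdR(\calA/H)$.

\begin{lemma}\label{lem:charts}
The scheme $H$ has a finite cover by affine open sets $U$, each equipped with \'etale coordinates $t_1,\dots,t_\nu$ over $\Z$, a basis $\omega_1,\dots,\omega_d$ of invariant differentials on $\calA_U$, and a vector field $\partial$, such that
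\begin{equation}\label{eq:basis}
\omega_1,\dots,\omega_d,\ \nabla_\partial\omega_1,\dots,\nabla_\partial\omega_d
\end{equation}
is a basis of $\HdR(\calA_U/U)$.
\end{lemma}

\begin{proof}
The moduli stack of principally polarized abelian schemes is smooth over $\Z$. The Kodaira--Spencer map identifies its tangent bundle with the bundle of symmetric bilinear forms on invariant differentials \cite[Sections~I.4 and~III.9]{FC}. The scheme $H$ is a $\mathrm{PGL}_{m+1}$-torsor over this stack. Hence $H$ is smooth, and its Kodaira--Spencer map is surjective. Choose $\omega_1,\dots,\omega_d$ locally, and let $\partial$ be a vector field that maps to the form with identity matrix.
\end{proof}

We fix such a cover. Let $a\in U(R)$ and put $D\coloneqq\HdR(A_a/R)$, with the basis \eqref{eq:basis}. The ideal $\mm\subset S$ has divided powers
\begin{equation}\label{eq:pd}
(pu+\eps v)^{[j]}=\frac{p^j}{j!}u^j+\eps\,\frac{p^{j-1}}{(j-1)!}u^{j-1}v\qquad(u,v\in R,\ j\geq1).
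\end{equation}
As $p>2$, we have $v_p(p^j/j!)\geq j/2$, so these vanish for $j>2n$.

We use the following standard facts about crystalline cohomology; see \cite[Sections~6 and~7]{BO} and \cite[Section~2.5]{BBM}. For every $y\in U(S)$ with $\ol y=\ol a$ there is a canonical isomorphism
\[
c_y\colon \HdR(A_y/S)\xrightarrow{\ \sim\ } D\otimes_R S.
\]
If $x$ is a second such point and $f\colon A_x\to A_y$ is a homomorphism, then
\begin{equation}\label{eq:funct}
c_x\circ f^*=(\ol f{}^*\otimes 1)\circ c_y,
\end{equation}
where $\ol f{}^*$ is the action of the endomorphism $\ol f$ of $A_{\ol a}$ on $D$. Finally, for a section $e$ of $\HdR(\calA_U/U)$ we have Taylor's formula
\begin{equation}\label{eq:taylor}
c_y(y^*e)=\sum_{j_1,\dots,j_\nu\geq0} a^*\bigl(\nabla_{\partial/\partial t_1}^{j_1}\cdots\nabla_{\partial/\partial t_\nu}^{j_\nu}e\bigr)\otimes\prod_{i=1}^\nu\bigl(t_i(y)-t_i(a)\bigr)^{[j_i]}.
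\end{equation}

\begin{definition}
The \defi{period matrix} of $y$ is the $2d\times d$ matrix
\[
\Pi(y)=\Pi_0(y)+\eps\,\Pi_1(y)
\]
whose $j$th column is $c_y(y^*\omega_j)$. Here $\Pi_0(y)$ and $\Pi_1(y)$ have entries in $R$.
\end{definition}

\begin{lemma}\label{lem:period}
The matrix $\Pi(y)$ can be computed from $a$ and $y$ in polynomial time.
\end{lemma}

\begin{proof}
At most $(2n+1)^\nu$ terms of \eqref{eq:taylor} are nonzero, and $\nu$ is fixed. Represent a section of $\HdR(\calA_U/U)$ by a vector of polynomials in the fixed generators of $\mathcal O(U)$, with coefficients modulo $p^n$. Each operator $\nabla_{\partial/\partial t_i}$ raises degrees by $O(1)$. So all polynomials that occur have degree $O(n)$ in a fixed number of variables. The divided powers are given by \eqref{eq:pd}.
\end{proof}

Write $a+\eps\partial\in U(S)$ for the point at which a function $\phi$ takes the value $\phi(a)+\eps(\partial\phi)(a)$. The next proposition is the reason for working over $S$.

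\begin{proposition}\label{prop:recover}
Let $x=a+\eps\partial$, let $y\in U(S)$ satisfy $\ol y=\ol a$, and let $f\colon A_x\to A_y$ be an \'etale isogeny. Define a matrix $C=C_0+\eps C_1$ by $f^*(y^*\omega_j)=\sum_i C_{ij}\,x^*\omega_i$. Then the square matrix $\bigl(\Pi_0(y)\mid\Pi_1(y)\bigr)$ is invertible, and the matrix of $\ol f{}^*$ on $D$ is
\begin{equation}\label{eq:formula}
\begin{pmatrix}C_0&C_1\\0&C_0\end{pmatrix}\bigl(\Pi_0(y)\mid\Pi_1(y)\bigr)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:taylor} we have $c_x(x^*\omega_j)=a^*\omega_j+\eps\,a^*\nabla_\partial\omega_j$. Let $F$ be the matrix of $\ol f{}^*$, which has entries in $R$. Applying \eqref{eq:funct} to the classes $y^*\omega_j$ gives
\[
F\,\Pi(y)=\Pi(x)\,C=\begin{pmatrix}C_0+\eps C_1\\ \eps C_0\end{pmatrix}.
\]
Comparing the coefficients of $1$ and of $\eps$, we obtain
\[
F\,\bigl(\Pi_0(y)\mid\Pi_1(y)\bigr)=\begin{pmatrix}C_0&C_1\\0&C_0\end{pmatrix}.
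\]
Since $f$ is \'etale, $C_0$ is invertible. So both factors on the left are invertible.
\end{proof}

\section{Isogenies of small degree}\label{sec:isog}

In this section $\ell>\delta$ is a prime different from $p$, and running times are polynomial in $\ell n\log q$. Over a field, isogenies can be computed much more efficiently with theta functions \cite{LR}. We need them over the nonreduced ring $S$, so we give a direct method.

The first lemma is of the same kind as the first step of Pila's algorithm \cite{Pil}.

\begin{lemma}\label{lem:torsion}
The field $k(\ol J[\ell])$ and the list of all points of $\ol J[\ell]$ can be computed in expected polynomial time.
\end{lemma}

\begin{proof}
The field has degree at most $\#\GL_{2g}(\F_\ell)=\ell^{O(1)}$ over $k$. We obtain $(P,\ell P)$ from $(P,P)$ by $O(\log\ell)$ applications of the fixed morphisms
\[
(P,Q)\mapsto(P,2Q),\qquad (P,Q)\mapsto(P,P+Q).
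\]
Each is given by $O(1)$ local formulas of bounded degree, so there are $\ell^{O(1)}$ possible sequences of formulas. Each sequence composes to a tuple of rational functions of degree $\ell^{O(1)}$ in the coordinates of $P$. It is valid where a certain polynomial of degree $\ell^{O(1)}$ does not vanish.

For each sequence, add a variable that inverts this polynomial and impose $\ell P=0$. The result is a system of degree $\ell^{O(1)}$ in $O(1)$ variables with finitely many solutions. A Gr\"obner basis of such a system, and hence the minimal polynomial of each variable, can be computed with $\ell^{O(1)}$ field operations \cite{DFGS}. We factor these polynomials, construct their splitting field, and test all combinations of their roots. Every point of $\ol J[\ell]$ occurs for some sequence.
\end{proof}

Let $x\in H(B)$ and write $A=A_x$ and $\calL=\calL_A$. Let $\tau\colon A\to A$ be either $[-1]$ or the translation by a point of $A[\ell](B)$. Then $\tau^*\calL^\ell\simeq\calL^\ell$. A \defi{lift} of $\tau$ is an automorphism of $\Gamma_\ell$ of the form $e\mapsto u(\tau^*e)$, where $u$ is such an isomorphism. It is unique up to $B^\times$.

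\begin{lemma}\label{lem:theta}
A lift of $\tau$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Consider $\tau$ universally, over the base $H$ for $[-1]$ and over the base $\calA$ for translations. The bundle $\calL^\delta\otimes\tau^*\calL^{-1}$ is relatively ample. Its direct image is therefore locally free of positive rank and commutes with base change. So locally on the base the bundle has a section $\theta$ that is nonzero on every fiber, and the sections $\theta\cdot\tau^*X_i$ are represented by forms $\mu_i$ of degree $\delta$. The coefficients of $\mu=(\mu_0,\dots,\mu_m)$ are fixed regular functions, which we evaluate at the given point.

For $e\in\Gamma_\ell$, substitution gives $e(\mu)=\theta^\ell\cdot\tau^*e\in\Gamma_{\delta\ell}$. Consider the linear equations
\begin{equation}\label{eq:lift}
\Lambda(e)\,e'(\mu)=\Lambda(e')\,e(\mu)\quad\text{in }\Gamma_{(\delta+1)\ell}
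\end{equation}
for an unknown endomorphism $\Lambda$ of $\Gamma_\ell$, where $e$ and $e'$ run through a basis. The section $\theta$ is not a zero divisor, because $A$ is flat over $B$ and $\theta$ is nonzero on the integral scheme $\ol A$. So \eqref{eq:lift} says that $\Lambda(e)\otimes\tau^*e'=\Lambda(e')\otimes\tau^*e$. The sections $\tau^*e$ generate $\tau^*\calL^\ell$, so this holds exactly when $\Lambda$ is induced by a homomorphism $\tau^*\calL^\ell\to\calL^\ell$. The solutions thus form a free $B$-module of rank one, and any solution with nonzero reduction is a lift.
\end{proof}

\begin{myalgorithm}[Quotient by a maximal isotropic subgroup]\label{alg:quotient}\hfill

\noindent Input: a point $x\in H(S)$, an unramified extension $B$ of $S$, and the list $K(B)$, where $K\subset A_x[\ell]$ is a maximal isotropic finite \'etale subgroup that is split over $B$.\\
Output: a point $x'\in H(S)$ and forms $f_0,\dots,f_m$ of degree $\ell$ defining an $\ell$-isogeny $A_x\to A_{x'}$ with kernel $K$.
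\begin{enumerate}
\item Using Lemma~\ref{lem:theta} over $B$, compute a lift $\iota$ of $[-1]$ and a lift $\Lambda_Q$ of the translation by each $Q\in K(B)$.
\item Compute a basis $f_0,\dots,f_m$ of the $S$-module
\[
\Gamma'\coloneqq\{e\in\Gamma_\ell \mid \Lambda_Q\,\iota\, e=\iota\,\Lambda_Q\, e \text{ in }\Gamma_\ell\otimes_S B\text{ for all }Q\in K(B)\}.
\]
\item Compute the kernel $I'_\delta$ of the map $S[X_0,\dots,X_m]_\delta\to\Gamma_{\delta\ell}$ that sends $X_i$ to $f_i$.
\item Return the point $x'$ with equations $I'_\delta$ and origin $(f_0(0):\dots:f_m(0))$, and the forms $f_i$.
\end{enumerate}
\end{myalgorithm}

\begin{proposition}\label{prop:quotient}
Algorithm~\ref{alg:quotient} is correct and runs in polynomial time.
\end{proposition}

\begin{proof}
Let $f\colon A\coloneqq A_x\to A'\coloneqq A/K$ be the quotient map. Since $K$ is maximal isotropic, $A'$ has a unique principal polarization for which $f$ is an $\ell$-isogeny. By \eqref{eq:pull}, the total space of $\calL_A^\ell$ is the fiber product of $A$ and $\calL_{A'}$ over $A'$.

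A point $Q\in K(B)$ acts on this fiber product by translation on the first factor, which defines a lift $\Lambda_Q^0$. Similarly, $[-1]$ on the first factor and a symmetry of $\calL_{A'}$ on the second define a lift $\iota^0$. They satisfy
\[
(\Lambda_Q^0)^\ell=1,\qquad \Lambda_Q^0\,\iota^0=\iota^0(\Lambda_Q^0)^{-1}.
\]
The condition defining $\Gamma'$ does not change if $\iota$ and $\Lambda_Q$ are multiplied by units, so we may replace them by $\iota^0$ and $\Lambda_Q^0$. It then reads $(\Lambda_Q^0)^2e=e$. As $\ell$ is odd, this is equivalent to $\Lambda_Q^0e=e$.

Since $f$ is a $K$-torsor, it follows that $\Gamma'=f^*H^0(A',\calL_{A'})$. This module is free of rank $m+1$, and it is a direct summand of $\Gamma_\ell$ because $\#K$ is invertible in $S$. A basis embeds $A'$ in $\PP^m$ and so defines a point $x'\in H(S)$. Since $f^*$ is injective on sections, Step (3) finds the equations of $A'$. Finally, $K(B)$ has $\ell^d$ elements, and every step is linear algebra of size $\ell^{O(1)}$.
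\end{proof}

The forms $f_i$ have no common zero on $A_x$. We can therefore evaluate the isogeny at any point with values in a local $S$-algebra, and in particular at tangent vectors.

\section{Embedding and lifting Frobenius}\label{sec:lift}

Let $\ell_0<\ell_1<\cdots$ be the primes $\ell\neq p$ with $\ell>\delta$ and $\ell^2>2\cdot 6^d d!$. Let $r\geq1$ be minimal such that
\[
N\coloneqq\ell_1\cdots\ell_r>p.
\]
Then $r\leq 1+\log_2 p$, so $\ell_r=O(\log^2p)$ by Chebyshev's estimate, and $N\leq p\,\ell_r$. The algorithm of Rabin and Shallit \cite{RS} writes $N-p$ as a sum of four squares in expected time $(\log p)^{O(1)}$, with no unproved hypothesis. Multiplication by the corresponding quaternion is a $4\times4$ integer matrix $\gamma$ with
\[
\gamma^\top\gamma=\gamma\gamma^\top=N-p.
\]
Let $Z\coloneqq J^4\times J'^4$, with the product polarization. It has dimension $d$. Define an endomorphism of $\ol Z$ by
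\begin{equation}\label{eq:kappa}
\kappa\coloneqq\begin{pmatrix}\gamma&\pi^\dagger\\-\pi&\gamma^\top\end{pmatrix},
\end{equation}
where $\pi$ and $\pi^\dagger$ act on each of the four coordinates. The next lemma is the construction of Kani and Robert \cite{Kan,Rob23}.

\begin{lemma}\label{lem:kani}
The endomorphism $\kappa$ is an \'etale $N$-isogeny. Its kernel is the direct sum of the groups
\[
\ol K_i\coloneqq\{(\gamma^\top P,\pi P)\mid P\in\ol J[\ell_i]^4\},\qquad i=1,\dots,r,
\]
and $\ol K_i$ is maximal isotropic in $\ol Z[\ell_i]$.
\end{lemma}

\begin{proof}
The adjoint of $\kappa$ is $\kappa^\dagger=\left(\begin{smallmatrix}\gamma^\top&-\pi^\dagger\\ \pi&\gamma\end{smallmatrix}\right)$. Integer matrices commute with $\pi$ and $\pi^\dagger$, so $\kappa^\dagger\kappa=N$. Hence $\kappa$ is an $N$-isogeny, and its degree $N^d$ is prime to $p$.

We have $\kappa(\gamma^\top P,\pi P)=(NP,0)$, so $\ol K_i\subset\ker\kappa$. Since $\pi$ is injective on geometric points, $\ol K_i$ has $\ell_i^{8g}=\ell_i^d$ elements, and the sum of the $\ol K_i$ is the whole kernel. Finally, the Weil pairing satisfies
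\[
e_{\ell_i}(\gamma^\top P,\gamma^\top Q)\,e_{\ell_i}(\pi P,\pi Q)=e_{\ell_i}(P,Q)^{(N-p)+p}=1.\qedhere
\]
\end{proof}

Dividing by $\ker\kappa$ produces $\ol Z$ again, but in new coordinates. We will find the change of coordinates from the $\ell_0$-torsion.

\begin{lemma}\label{lem:count}
Let $A$ be a principally polarized abelian variety of dimension $d$ over $\ol{\F}_p$. A section of $\calL_A^2$ that vanishes on $A[\ell_0]$ is zero.
\end{lemma}

\begin{proof}
Suppose that the section is nonzero, with divisor $E$. The pullbacks under $[\ell_0]$ of the hyperplane sections through the origin form a linear system with class $\ell_0^2\calL_A$ and finite base locus $A[\ell_0]$. So $d-1$ general members meet $E$ in a finite scheme, which contains $A[\ell_0]$. This gives
\[
\ell_0^{2d}\leq E\cdot(\ell_0^2\calL_A)^{d-1}=2\cdot6^d d!\,\ell_0^{2d-2},
\]
contrary to the choice of $\ell_0$.
\end{proof}

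Zariski locally on $Y\times Y$, the abelian scheme $\calJ^4\times\calJ^4$ is the pullback of $\calA$ along a fixed morphism to $H$. By Lemma~\ref{lem:fixed}, we can therefore compute from $(s,\sigma(s))$ a point
\begin{equation}\label{eq:a}
a\in H(R)\quad\text{with}\quad A_a=Z.
\end{equation}
We can also convert points and cohomology classes between the two descriptions of $Z$. In a chart of $\calJ$, the map $\pi$ raises all coordinates to the power $p$, so it can be evaluated by repeated squaring.

\begin{myalgorithm}[Lift $\kappa$]\label{alg:lift}\hfill

\noindent Input: the matrix $\gamma$ and a point $x\in H(S)$ with $\ol x=\ol a$.\\
Output: a point $y\in H(S)$ with $\ol y=\ol a$, and an \'etale isogeny $\widetilde\kappa\colon A_x\to A_y$ that reduces to $\kappa$, given as a composite of $r+1$ maps of degree at most $\ell_r$ in the coordinates.
\begin{enumerate}
\item For $i=0,\dots,r$, list the points of $\ol J[\ell_i]$ using Lemma~\ref{lem:torsion}. Let $B_i$ be the unramified extension of $S$ with residue field $k(\ol J[\ell_i])$.
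\item For $i=1,\dots,r$, lift each point of $\ol K_i$ to $A_x(B_i)$. Multiply the lifts by an integer that is $1$ modulo $\ell_i$ and $0$ modulo $p^n$. Call the resulting list $K_i$.
\item Set $x_0\coloneqq x$. For $i=1,\dots,r$, apply Algorithm~\ref{alg:quotient} to $x_{i-1}$ and the list $\phi_{i-1}\cdots\phi_1(K_i)$, obtaining $\phi_i\colon A_{x_{i-1}}\to A_{x_i}$. Write $\phi\coloneqq\phi_r\cdots\phi_1$.
\item Find a nonzero square matrix $T$ of size $m+1$ over $k$ such that $T\,\ol\phi(Q)\wedge\kappa(Q)=0$ for all $Q\in\ol Z[\ell_0]$, where points are written as vectors of homogeneous coordinates.
\item Lift $T$ to a matrix $\widetilde T$ over $S$. Return $y\coloneqq\widetilde T x_r$ and $\widetilde\kappa\coloneqq\widetilde T\circ\phi$.
\end{enumerate}
\end{myalgorithm}

\begin{proposition}\label{prop:lift}
Algorithm~\ref{alg:lift} is correct and runs in expected polynomial time.
\end{proposition}

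\begin{proof}
The lifts in Step (2) are found by Lemma~\ref{lem:fixed}. The kernel of reduction on $A_x(B_i)$ has a filtration of length $n$ whose quotients are killed by $p$, because $\mm^{n+1}=0$. So Step (2) produces the unique $\ell_i$-torsion lift of each point. Thus $K_i$ lists the points of the finite \'etale subgroup of $A_x$ that lifts $\ol K_i$, which is maximal isotropic. The map $\phi_{i-1}\cdots\phi_1$ has degree prime to $\ell_i$ and raises the Weil pairing to the power $\ell_1\cdots\ell_{i-1}$. The image of $K_i$ is therefore maximal isotropic, and Step (3) is valid.

By Lemma~\ref{lem:kani}, the maps $\ol\phi$ and $\kappa$ are $N$-isogenies with the same kernel. Hence $\kappa=\tau\circ\ol\phi$ for an isomorphism $\tau\colon A_{\ol x_r}\to\ol Z$ of polarized abelian varieties. By \eqref{eq:pull}, it is given by a matrix $T_0\in\GL_{m+1}(k)$, and $T_0\ol x_r=\ol a$. So the linear system in Step (4) has a nonzero solution.

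Let $T$ be any solution. The quadrics
\[
(TX)_i(T_0X)_j-(TX)_j(T_0X)_i
\]
vanish on $\ol\phi(\ol Z[\ell_0])=A_{\ol x_r}[\ell_0]$, and so on all of $A_{\ol x_r}$ by Lemma~\ref{lem:count}. The ratios $(TX)_i/(T_0X)_i$ then glue to a regular function on $A_{\ol x_r}$, which is a constant $c\in k$. No nonzero linear form vanishes on $A_{\ol x_r}$, so $T=cT_0$. This proves that $\ol y=\ol a$ and that $\widetilde\kappa$ reduces to $\kappa$.

There are $O(\log p)$ primes $\ell_i$, each of size $O(\log^2p)$, and each list has $\ell_i^{O(1)}$ entries. The maps $\phi_i$ are evaluated one after another and are never composed symbolically. The rings $B_i$ are used one at a time. In Step (4) we write each point of $\ol Z[\ell_0]$ as $(P,\pi P')$ with $P,P'\in\ol J[\ell_0]^4$, and use
\[
\kappa(P,\pi P')=\bigl(\gamma P+pP',\ \pi(\gamma^\top P'-P)\bigr).
\]
The bound on the running time now follows from Section~\ref{sec:isog}.
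\end{proof}

\section{The Frobenius matrix algorithm}\label{sec:main}

We now combine the lift of $\kappa$ with Proposition~\ref{prop:recover}.

\begin{myalgorithm}[Frobenius and Verschiebung]\label{alg:main}\hfill

\noindent Input: a finite field $k$ of odd characteristic, a precision $n$, and a point $s\in Y(W_n(k))$.\\
Output: the matrices of $\pi^*$ and $(\pi^\dagger)^*$ in the chosen basis.
\begin{enumerate}
\item Compute the primes $\ell_0,\dots,\ell_r$ and the matrix $\gamma$.
\item Compute the point $a$ of \eqref{eq:a} and an open set $U$ from Lemma~\ref{lem:charts} that contains it. Set $x\coloneqq a+\eps\partial$.
\item Apply Algorithm~\ref{alg:lift} to obtain $\widetilde\kappa\colon A_x\to A_y$.
\item Evaluate $\widetilde\kappa$ on a basis of tangent vectors at the origin. This gives the matrix $C$ of $\widetilde\kappa^*$ on invariant differentials.
\item Compute $\Pi(y)$ by Lemma~\ref{lem:period}, and form the matrix \eqref{eq:formula}.
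\item Rewrite this matrix in the chosen basis of $\HdR(J/R)^4\oplus\HdR(J'/R)^4$. Return the negative of the block from the fifth summand to the first, and the block from the first summand to the fifth.
\end{enumerate}
\end{myalgorithm}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:main} is correct, and its expected running time is $(n\log q)^{O(1)}$.
\end{theorem}

\begin{proof}
Since $\ol y=\ol a$, the point $y$ lies in $U(S)$. By Propositions~\ref{prop:recover} and~\ref{prop:lift}, Step (5) gives the action of $\kappa$ on $\HdR(Z/R)$. Let $\mathrm{in}_j$ and $\mathrm{pr}_j$ be the inclusion of, and projection to, the $j$th of the eight factors of $Z$. These maps are defined over $R$ and induce the decomposition in Step (6). By \eqref{eq:kappa}, on the special fiber we have
\[
\mathrm{pr}_5\circ\kappa\circ\mathrm{in}_1=-\pi,\qquad \mathrm{pr}_1\circ\kappa\circ\mathrm{in}_5=\pi^\dagger.
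\]
So the output is correct.

Steps (1) and (3) take expected polynomial time by Section~\ref{sec:lift}, and Step (5) takes polynomial time by Lemma~\ref{lem:period}. Step (4) evaluates $r+1$ maps of degree $O(\log^2p)$ at $d$ points over the dual numbers of $S$. Steps (2) and (6) fall under Lemma~\ref{lem:fixed}.
\end{proof}

This proves Theorem~\ref{in:A}.

\begin{remark}
Random bits are used only to find four squares, to factor polynomials over finite fields, and to construct extension fields. No $p$-adic precision is lost: the input and the output are both given modulo $p^n$.
\end{remark}

\section{\texorpdfstring{$p$}{p}-adic heights}\label{sec:heights}

In this section $k=\F_p$. Once the unit root subspace is known, the canonical height can be computed from the group laws on the Poincar\'e torsor and on the universal vector extension. Describing $p$-adic integrals by group logarithms is classical \cite{CG,Zar}. We check that it gives a polynomial running time.

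\subsection{Logarithms}

Let $\mathcal G$ be a fixed smooth, separated, commutative group scheme of finite type over a scheme of finite type over $\Z$. Locally along the zero section, we fix generators $t=(t_1,\dots,t_e)$ of its ideal, where $e$ is the relative dimension. Their differentials are coordinates on the Lie algebra.

\begin{lemma}\label{lem:log}
Let $z\in\mathcal G(\Z_p)$, let $M\geq 1$ be an integer that kills $\ol z$, and put $v=v_p(M)$. Then $\log z\in p^{-v}\Z_p^e$. It can be computed modulo $p^n$ from $z$ modulo $p^{2(n+v)+2}$, in time polynomial in $n$, $\log p$, and $\log M$.
\end{lemma}

\begin{proof}
The components of the formal logarithm are primitives of integral differentials. So the logarithm is $t$ plus higher terms, and the coefficients in degree $i$ have valuation at least $-v_p(i)$. Since $p>2$, we have $v_p(i)\leq i-2$ for $i\geq2$. It follows that $t(z')\equiv0\bmod p^j$ with $j\geq1$ implies $\log z'\equiv t(z')\bmod p^{2j}$. Taking $z'=Mz$ proves the first claim.

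Now take $z'=p^{n+v}Mz$, for which we may take $j=n+v+1$. Then
\[
\log z\equiv\frac{t(z')}{p^{n+v}M}\mod p^n.
\]
We compute $z'$ modulo $p^{2j}$ by doubling and adding, using Lemma~\ref{lem:fixed}.
\end{proof}

\subsection{The local height}

Let $s\in Y(\Z_p)$ be such that $J=\calJ_s$ has ordinary reduction, and let $\Phi$ be the Frobenius on $\HdR(J/\Z_p)$. This module is the direct sum of the \defi{unit root part} $W$, on which $\Phi$ is bijective, and a part on which $\Phi$ is divisible by $p$. Moreover,
\begin{equation}\label{eq:split}
\HdR(J/\Z_p)=H^0(J,\Omega^1)\oplus W.
\end{equation}

Let $\calP^\times$ be the Poincar\'e torsor over $J\times J^\vee$. For $b\in J^\vee(\Z_p)$, its restriction $G_b$ to $J\times\{b\}$ is an extension of $J$ by $\G_m$. Let $J^\natural$ be the universal vector extension of $J^\vee$. Its points are pairs $(b,\eta)$, where $\eta$ is an invariant differential on $G_b$ that restricts to the standard one on $\G_m$. Its Lie algebra is $\HdR(J/\Z_p)$, and the kernel of $J^\natural\to J^\vee$ is $H^0(J,\Omega^1)$ \cite[Chapter~I]{MM}.

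By \eqref{eq:split}, each $b$ has a unique lift $(b,\eta_b)\in J^\natural(\Q_p)$ whose logarithm lies in $W\otimes\Q_p$. Define
\[
\psi\colon\calP^\times(\Z_p)\to\Q_p,\qquad \psi(z)\coloneqq\langle\eta_b,\log_{G_b}z\rangle\quad\text{for }z\in G_b(\Z_p).
\]
By a theorem of Coleman \cite{Col}, this is the canonical splitting of the biextension constructed by Mazur and Tate \cite{MT}, and for a Jacobian it gives the Coleman--Gross local height \cite{CG} attached to $W$. It is thus the function $\psi$ of \cite[Section~3.3]{DHS} for the unit root splitting.

\begin{myalgorithm}[The canonical local height]\label{alg:height}\hfill

\noindent Input: an odd prime $p$, a precision $n$, a point $s\in Y(\Z_p)$ of ordinary reduction, and a point $z\in G_b(\Z_p)\subset\calP^\times(\Z_p)$, with $s$ and $z$ given modulo $p^{2n+12g+2}$.\\
Output: $\psi(z)$ modulo $p^n$.
\begin{enumerate}
\item Set $n'\coloneqq n+4g$. Compute $\Phi$ modulo $p^{n'}$ by Algorithm~\ref{alg:main}.
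\item Compute $\#\ol J(\F_p)=\det(1-\Phi)$ and set $M\coloneqq p(p-1)\#\ol J(\F_p)$.
\item Compute $W$ modulo $p^{n'}$ as the image of $\Phi^{n'}$.
\item Choose any lift $(b,\eta)\in J^\natural(\Z_p)$. Compute $\log(b,\eta)$ and $\log_{G_b}z$ modulo $p^{n'}$ by Lemma~\ref{lem:log}.
\item Let $\omega\in H^0(J,\Omega^1)\otimes\Q_p$ be the first component of $\log(b,\eta)$ in \eqref{eq:split}. Return $\langle\eta-\omega,\log_{G_b}z\rangle$.
\end{enumerate}
\end{myalgorithm}

\begin{theorem}\label{thm:local}
Algorithm~\ref{alg:height} is correct, and its expected running time is $(n\log p)^{O(1)}$.
\end{theorem}

\begin{proof}
We have $0<\#\ol J(\F_p)\leq(1+\sqrt p)^{2g}<p^{2g}$. So Step (2) determines this integer exactly, and $v\coloneqq v_p(M)\leq2g$. Step (3) is correct because $\Phi^{n'}$ is bijective on $W$ and divisible by $p^{n'}$ on a complement.

The group $G_b(\F_p)$ is an extension of $\ol J(\F_p)$ by $\F_p^\times$. The group $J^\natural(\F_p)$ is an extension of $\ol J{}^\vee(\F_p)\simeq\ol J(\F_p)$ by $\F_p^g$. Hence $M$ kills both. These group schemes are fibers of fixed group schemes over $\calJ^\vee$ and $Y$, so Lemma~\ref{lem:log} applies. The lift $(b,\eta)$ is found by Lemma~\ref{lem:fixed}.

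The logarithm of $J^\natural$ is the identity on $H^0(J,\Omega^1)$, so $\eta_b=\eta-\omega$. Both logarithms have denominators dividing $p^{v}$, and the projection in \eqref{eq:split} is integral. The error in Step (5) is therefore divisible by $p^{n'-2v}$, and so by $p^n$. The running time follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:log}.
\end{proof}

\begin{corollary}\label{cor:global}
Fix a principally polarized abelian variety $J$ over $\Q$ and points $P,Q\in J(\Q)$. For odd primes $p$ of good ordinary reduction, the canonical height $h(P,Q)$ and the $p$-adic regulator of $J$ can be computed modulo $p^n$ in expected time $(n\log p)^{O(1)}$.
\end{corollary}

\begin{proof}
Take $Y=\Spec\Z[1/\Delta]$, where $\Delta$ is the product of the bad primes. Choose $c\geq1$ such that $cQ$ lies in the identity component of the N\'eron model. The Poincar\'e torsor extends over the product of the N\'eron model and its identity component. Since $\operatorname{Pic}(\Z)=0$, it has a $\Z$-point $z$ above $(P,cQ)$, and this point does not depend on $p$. The local splittings away from $p$ vanish on integral points. So, with the cyclotomic character normalized to be $\log_p$ on $\Z_p^\times$, we have $c\,h(P,Q)=\psi(z)$; see \cite{MT} or \cite[Section~3.3]{DHS}. Now apply Theorem~\ref{thm:local}.

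The regulator is a determinant of fixed size in such heights. Their valuations are bounded below independently of $p$, so $O(1)$ further digits suffice.
\end{proof}

\begin{remark}
For a curve over $\Q$, the sections $\widetilde{j_b}$ of geometric quadratic Chabauty are fixed morphisms. So Theorem~\ref{thm:local} computes the values of $\psi\circ\widetilde{j_b}$ and the global heights required in \cite[Sections~5 and~6]{DHS}, for any curve, hyperelliptic or not. Steps (4) and (5) work equally well for any other given complement $W$, also at nonordinary primes. In that case Pila's algorithm could replace Step (1). It is the canonical choice of $W$ that needs Theorem~\ref{thm:main}.
\end{remark}

\section{Binomial coefficients and class numbers}\label{sec:binomial}

Let $X$ be a curve over $\F_p$. Represent a class in $\HdR(X/\F_p)$ by regular forms on an open cover whose differences are exact. By a theorem of Oda \cite[Section~5]{Oda}, Verschiebung sends this class to the global form obtained by applying the Cartier operator $\mathcal C$ to any one of them. In particular, if a meromorphic form $\omega$ is locally the sum of a regular form and an exact form, then Verschiebung sends its class to that of $\mathcal C\omega$. We apply this to Fermat curves.

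\begin{theorem}\label{thm:binomial}
Fix integers $0<v<u<w$. For primes $p$, each of the following can be computed by a Las Vegas algorithm in expected time $(\log p)^{O(1)}$:
\begin{enumerate}
\item the binomial coefficient $\binom{\lfloor up/w\rfloor}{\lfloor vp/w\rfloor}$ modulo $p$;
\item the factorial $\lfloor p/w\rfloor!$ modulo $p$, when $\gcd(w,p-1)=1$;
\item the factorial $\left(\frac{p-1}2\right)!$ modulo $p$, and the class number of $\Q(\sqrt{-p})$ modulo $4$, when $p\equiv3\bmod4$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may ignore finitely many primes. On the Fermat curve $x^w+y^w=1$ consider the forms
\[
\omega_{i,j}\coloneqq x^{i-1}y^{-j}\,dx,\qquad 0<i,j<w.
\]
They are regular on the affine curve and have order $j-i-1$ at each point at infinity. For $\zeta^w=1$, the automorphism $(x,y)\mapsto(\zeta x,\zeta y)$ fixes these points and multiplies $\omega_{i,j}$ by $\zeta^{i-j}$. So for $i\neq j$ the form has no residues. It is then locally the sum of a regular form and an exact form over $\Q$, and hence over some ring $\Z[1/\Delta]$ with $w\mid\Delta$. It thus defines a fixed class in de Rham cohomology.

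Write $up=we+u'$ and $vp=wf+v'$ with $0<u',v'<w$. Then $u'\neq v'$ and $f\leq e<p$, and
\[
\omega_{v',u'}=y^{-up}x^{v'}(1-x^w)^e\,\frac{dx}{x}=y^{-up}\sum_{i=0}^e(-1)^i\binom ei x^{v'+wi}\,\frac{dx}x.
\]
The exponent $v'+wi$ is divisible by $p$ only for $i=f$. Therefore
\[
\mathcal C\omega_{v',u'}=(-1)^f\binom ef\,\omega_{v,u}.
\]
The form $\omega_{v,u}$ is regular and nonzero modulo $p$, so its class is nonzero. We can thus read off $\binom ef$ from the Verschiebung matrix, and (1) follows from Theorem~\ref{thm:main} with $n=1$.

For (2), put $n_j=\lfloor jp/w\rfloor$. The difference $n_j-n_1$ is $n_{j-1}$ or $n_{j-1}+1$. Set $c_j=1$ in the first case and $c_j=n_{j-1}+1$ in the second. Since $n_{w-1}=p-1-n_1$, Wilson's theorem gives
\[
\prod_{j=2}^{w-1}c_j\binom{n_j}{n_1}=\frac{n_{w-1}!}{(n_1!)^{w-1}}\equiv\frac{(-1)^{n_1+1}}{(n_1!)^w}\mod p.
\]
By (1) we can compute $(n_1!)^w$. When $\gcd(w,p-1)=1$, one exponentiation recovers $n_1!$.

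For (3), let $p\equiv3\bmod 4$ with $p>3$, and let $h(-p)$ be the class number. Mordell \cite{Mor} showed that
\[
\left(\tfrac{p-1}{2}\right)!\equiv(-1)^{(h(-p)+1)/2}\mod p.
\]
Part (1) with $(v,u,w)=(1,2,4)$ computes
\[
\binom{(p-1)/2}{(p-3)/4}\equiv\left(\tfrac{p-1}{2}\right)!\cdot\frac{4}{\left(\left(\frac{p-3}{4}\right)!\right)^2}\mod p.
\]
The last factor is a square and $-1$ is not. So the Legendre symbol of this binomial coefficient is $(-1)^{(h(-p)+1)/2}$. As $h(-p)$ is odd, this determines it modulo $4$.
\end{proof}

\section{Example}\label{sec:example}

We show by hand how a separable isogeny reveals the action of Frobenius. For a very small prime, an isogeny of small degree may already exist in dimension one. We can then omit the embedding \eqref{eq:kappa} and reduce differentials directly.

Let $E$ be the supersingular curve $y^2=x^3-x$ over $\F_7$, with the basis $\omega=dx/y$ and $\eta=x\,dx/y$ of $\HdR(E/\F_7)$. It has $8$ rational points, so $\pi^\dagger=-\pi$. The characteristic polynomial of Frobenius is $T^2+7$. It shows that $(\pi^\dagger)^*$ is nilpotent, but it does not determine $(\pi^\dagger)^*\eta$.

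The isogeny $1+\pi^\dagger=1-\pi$ has kernel $E(\F_7)$, which contains $E[2]$. Hence
\[
1+\pi^\dagger=2\theta
\]
for an endomorphism $\theta$ of degree $2$. The kernel of $\theta$ is $2E(\F_7)$, which is generated by $2\cdot(4,2)=(1,0)$. Since $\pi^*\omega=0$, we have $\theta^*\omega=\omega/2$, and V\'elu's formula gives
\[
x\circ\theta=4\Bigl(x+\frac{2}{x-1}\Bigr).
\]
Using the exact form
\[
2\,d\Bigl(\frac{y}{x-1}\Bigr)=\Bigl(x-1-\frac{2}{x-1}\Bigr)\omega,
\]
we find that $\theta^*\eta=4\eta-2\omega$ in cohomology. Therefore
\[
(\pi^\dagger)^*\eta=2\theta^*\eta-\eta=3\omega.
\]

This agrees with the usual computation of the Cartier operator, which expands $(x^3-x)^{(p-1)/2}$ and takes the coefficient of $x^{p-2}$. For $p=7$ that coefficient is $\binom31=3$. As $3$ is not a square modulo $7$, the proof of Theorem~\ref{thm:binomial} gives $h(-7)\equiv1\bmod4$, and indeed $h(-7)=1$.

\end{document}
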